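# Pebble Games and the Number of Realizations of Laman Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Laman graph with generic edge lengths has finitely many complex realizations in the plane, up to congruence. We prove that on $n$ vertices there are at most $3^{n-3}$ of them, and that some Laman graphs have $3^{n-o(n)}$. This determines the exponential growth rate of the maximum. Both bounds come from counting the final positions of a pebble game. In three dimensions, a similar count gives the exact number of realizations of every triangulated sphere.

## 1. Introduction

Let $G=(V,E)$ be a graph on $n>d$ vertices, with prescribed squared edge lengths $\lambda\in\mathbb C^E$. A *realization* in dimension $d$ is a map $p:V\to\mathbb C^d$ such that $\sum_i(p_{u,i}-p_{v,i})^2=\lambda_{uv}$ for every edge $uv$. Two realizations are *congruent* if they differ by a translation and a complex orthogonal map, reflections included.

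The graph is *minimally rigid* if it has $dn-\binom{d+1}{2}$ edges and generic lengths can be realized. The number $c_d(G)$ of congruence classes is then finite, and is the same for all generic lengths. We write $M_d(n)$ for its maximum over graphs on $n$ vertices. In the plane, the minimally rigid graphs are the $(2,3)$-tight, or *Laman*, graphs [16].

**Historical overview.** The problem of how fast the number of realizations can grow goes back to Borcea and Streinu [5], who proved an upper bound of order $4^n/\sqrt n$ in the plane. Steffens and Theobald [21] obtained the same base $4$ from mixed volumes. Bartzos, Emiris and Schicho [2] bounded $c_d(G)$ by counting orientations with prescribed out-degrees. Their method led to the first base below $4$ [4], and then to the best general bounds we know of, $M_2(n)=O(3.47^n)$ and $M_3(n)=O(6.33^n)$, due to Bartzos, Emiris and Tzamos [3].

For individual Laman graphs, Capco et al. [6] compute $c_2(G)$ by a tropical recursion, and Clarke et al. [7] bound it by an evaluation of the Tutte polynomial. Lower bounds on $M_d(n)$ have come from gluing copies of small graphs whose realizations are counted by computer. In this way Grasegger, Koutschan and Tsigaridas [15] reached bases of about $2.51$ in the plane and $3.07$ in space. Later computations [14] improve these constants by the same method.

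The computations in [2] also indicate that the orientation bound is *exact* for planar graphs in three dimensions, that is, for triangulated spheres. This was left open there.

The pebble games of Lee and Streinu [17] recognize sparse graphs by placing pebbles on the vertices and paying for each edge with a pebble from one of its endpoints. Streinu and Theran [22] gave the pebbles colors, so that a completed game displays a decomposition into trees. These algorithms find *one* way to finish the game. We count *all* of them.

**Our results.** We relate the final positions of pebble games to the solutions of the edge-length equations, and obtain the following.

1. **Upper bound:** every Laman graph on $n\ge3$ vertices has $c_2(G)\le 3^{n-3}$.
2. **Growth rate:** $\lim_{n\to\infty}M_2(n)^{1/n}=3$.
3. **Polyhedra:** a triangulated sphere on $n\ge4$ vertices has $c_3(G)=2^{n-4}\sigma(G)$, where $\sigma(G)$ is its number of Schnyder woods.
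4. **Lower bound in space:** $M_3(n)\ge 5^{n-O(\sqrt n)}$.

The first two settle the growth problem for complex realizations in the plane. The third confirms the exactness observed in [2]. The upper bound also applies to real realizations with generic lengths. We do not determine the growth rate of the real count, nor that of $M_3(n)$.

## 2. Properties of Pinned Graphs

We first recall how the solutions of a square polynomial system are counted. We then remove the congruences by pinning vertices, in coordinates where every squared length is a product of two affine forms.

**Polynomial maps.** A point is *regular* for a polynomial map $F:\mathbb C^D\to\mathbb C^D$ if the Jacobian of $F$ is invertible there. The *fiber* over $\lambda$ is $F^{-1}(\lambda)$.

**Lemma 1 (Properties of polynomial maps).**

1. *There is an integer $\deg F\ge0$ such that, for all $\lambda$ outside a proper algebraic subset, the fiber over $\lambda$ consists of exactly $\deg F$ points, all regular. We call these $\lambda$ generic.*
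2. *Every fiber contains at most $\deg F$ regular points.*

**Proof.** (1) is standard; see [20]. (2) By the inverse function theorem, distinct regular points over $\lambda$ give distinct points over every nearby value. Generic values are dense. ∎

**Pinned graphs.** A *pinned graph* $H$ is a simple graph whose vertices are divided into $N\ge1$ *free* vertices and a nonempty set of *pins*. It has exactly $2N$ edges, none of which joins two pins. Merging all the pins into one vertex gives a loopless multi-graph $\bar H$ with $N+1$ vertices and the same edges.

As in [6], we use the coordinates $z=x+iy$ and $w=x-iy$ on $\mathbb C^2$. The pins receive fixed positions, and the unknowns are the vectors $z,w\in\mathbb C^N$ of coordinates of the free vertices. For each edge $e=uv$, fix an order of its endpoints and put
$$A_e(z)=z_u-z_v,\qquad B_e(w)=w_u-w_v .$$
The squared length of $e$ is $A_eB_e$. The *length map* of $H$ is therefore
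$$F_H:\mathbb C^{2N}\to\mathbb C^{2N},\qquad F_H(z,w)=\big(A_e(z)B_e(w)\big)_e .$$

**Lemma 2 (Cycles and trees).**

1. *For every cycle of $\bar H$, a signed sum of the forms $A_e$ over its edges is constant.*
2. *For every spanning tree $T$ of $\bar H$, the affine map $z\mapsto(A_e(z))_{e\in T}$ is a bijection.*

*The same holds for the forms $B_e$.*

**Proof.** (1) Choose the signs by walking around the cycle. The coordinates of the free vertices cancel. (2) Recover the $z_v$ one at a time, moving along $T$ away from the merged pin. ∎

**Pinning an edge.** Let $G$ be a graph with $n\ge3$ vertices and $2n-3$ edges, and let $ab$ be one of its edges. Delete $ab$, pin $a$ at $(z,w)=(0,0)$, and pin $b$ at $(1,1)$. This gives a pinned graph $G_{ab}$ with $n-2$ free vertices.

**Lemma 3.** *The graph $G$ is Laman if and only if $\deg F_{G_{ab}}>0$. In that case, $\deg F_{G_{ab}}=2c_2(G)$.*

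**Proof.** Scaling all the lengths does not change the number of realizations, so we take $\lambda_{ab}=1$ and the other lengths generic. The congruences are the maps $(z,w)\mapsto(tz+s,\,t^{-1}w+s')$, possibly followed by the exchange of $z$ and $w$. Hence every realization is congruent to one that puts $a$ and $b$ at their pinned positions.

Only the identity and the exchange fix both pins. The placements fixed by the exchange form a space of dimension $n-2<2(n-2)$, so a generic fiber contains none of them. Each congruence class therefore meets the fiber in exactly two points. ∎

## 3. The Basic Colored Pebble Game

We use the two-color game of [22], played on a pinned graph. The algorithms of [17, 22] move pebbles by reversing directed paths. We will need only the positions in which the game can end, so we describe it without these moves.

> **The colored pebble game.**
>
> **Input:** A pinned graph $H$.
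>
> **Setup:** Each free vertex holds one red and one blue pebble. The pins hold none.
>
> **Allowable move:** Choose an uncovered edge and *cover* it with a pebble taken from one of its endpoints. The edge is directed away from that endpoint and takes the color of the pebble.
>
> **Rule:** No directed cycle may have all its edges of one color.
>
> **Output:** A *final position*, in which every edge is covered. It consists of the colors and directions of the edges.

Let $\tau(H)$ be the number of final positions.

**Lemma 4 (Invariants of the final positions).** *In a final position, the red edges and the blue edges each form a spanning tree of $\bar H$, directed toward the merged pin. Every ordered partition of the edges into two spanning trees of $\bar H$ comes from exactly one final position.*

**Proof.** There are as many edges as pebbles, so every free vertex has exactly one outgoing edge of each color. By the rule, following the edges of one color leads to a pin. This proves the first statement. For the second, direct both trees toward the merged pin. ∎

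**Counting analysis.** We bound $\tau$ by a Henneberg reduction. The bound does not refer to the pins, so we state it for multi-graphs.

**Lemma 5 (Number of final positions).** *A multi-graph $K$ with $N+1\ge2$ vertices and $2N$ edges has at most $2\cdot3^{N-1}$ ordered partitions into two spanning trees.*

**Proof.** We use induction on $N$. For $N=1$ there are at most two partitions. Let $N\ge2$, and assume that a partition exists. Then $K$ has no loops, and every vertex meets both trees. The average degree is less than $4$, so some vertex $v$ has degree $2$ or $3$.

If $v$ has degree $2$, it is a leaf of both trees. A partition of $K$ is determined by a partition of $K-v$ and one of two colorings of the edges at $v$.

If $v$ has degree $3$, then in every partition two of its edges, say $vx$ and $vy$, lie in one tree, and $v$ is a leaf of the other. Delete $v$ and add a new edge $xy$, colored like $vx$ and $vy$. The result is a partition into two spanning trees of a multi-graph with $N$ vertices and $2N-2$ edges. That multi-graph depends only on the pair of edges at $v$, and there are three such pairs. The pair and the new partition together determine the old partition.

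In both cases the count for $K$ is at most $3\cdot(2\cdot 3^{N-2})$. ∎

## 4. Final Positions Bound the Realizations

We now connect the game to the length map.

**Theorem 6 (Final Positions and Realizations).** *For every pinned graph $H$ and any positions of its pins, $\deg F_H\le\tau(H)$.*

Applying this to $G_{ab}$, together with Lemmas 3, 4 and 5, gives the upper bound.

**Corollary 7.** *Every Laman graph $G$ on $n\ge3$ vertices satisfies $c_2(G)\le3^{n-3}$.*

The theorem can be read as an intersection bound for closures of linear spaces in a product of projective lines, whose multidegrees were computed by Ardila and Boocher [1]. We give a direct proof, in which the final positions appear as the solutions of a perturbed system.

For $\alpha,\beta\in\mathbb C^{2N}$, define the *shifted* length map
$$F_{\alpha,\beta}(z,w)=\Big(\big(A_e(z)-\alpha_e\big)\big(B_e(w)-\beta_e\big)\Big)_e .$$
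Around any cycle of $\bar H$, the signed sums of the factors $A_e-\alpha_e$ and of the factors $B_e-\beta_e$ are constants, by Lemma 2. We call the shift *general* if all these constants are nonzero. This excludes finitely many hyperplanes, so general shifts are dense.

**Lemma 8.** *For a general shift, each final position determines a regular zero of $F_{\alpha,\beta}$, and distinct positions determine distinct zeros.*

**Proof.** By Lemma 2(2), there is a unique point $(z,w)$ with $A_e=\alpha_e$ on the red tree and $B_e=\beta_e$ on the blue tree. It is a zero of $F_{\alpha,\beta}$.

A red edge $e$ closes a cycle with the blue tree. The shift is general, so $B_e\ne\beta_e$ at this point. Similarly, $A_e\neq\alpha_e$ for every blue edge. Thus the colors, and hence the position, can be recovered from the point.

The row of the Jacobian indexed by a red edge is a nonzero multiple of $dA_e$. The row indexed by a blue edge is a nonzero multiple of $dB_e$. These rows are linearly independent by Lemma 2(2). ∎

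**Lemma 9.** *For a general shift, every sequence of points along which $F_{\alpha,\beta}$ tends to $0$ has a subsequence converging to one of the zeros of Lemma 8.*

**Proof.** At each point of the sequence, color $e$ red if $|A_e-\alpha_e|\le|B_e-\beta_e|$, and blue otherwise. Pass to a subsequence on which this coloring is constant. Then $A_e-\alpha_e\to0$ on the red edges and $B_e-\beta_e\to0$ on the blue edges.

Neither color contains a cycle of $\bar H$, since the signed sum around that cycle would be a nonzero constant tending to $0$. Each color therefore has at most $N$ edges. There are $2N$ edges in all, so both colors are spanning trees. By Lemma 2(2), the subsequence converges to the zero determined by these two trees. ∎

**Lemma 10.** *For a general shift, $\deg F_{\alpha,\beta}=\tau(H)$.*

**Proof.** Surround the $\tau(H)$ zeros of Lemma 8 by disjoint open sets, each mapped bijectively onto a neighborhood of $0$. By Lemma 9, every fiber over a sufficiently small $\lambda$ lies in the union of these sets. Such a fiber has exactly $\tau(H)$ points, and some of these small $\lambda$ are generic. ∎

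**Proof of Theorem 6.** Choose $\lambda$ generic for $F_H=F_{0,0}$, so that its fiber consists of $\deg F_H$ regular points. By the implicit function theorem, they persist as distinct regular solutions of $F_{\alpha,\beta}=\lambda$ for all sufficiently small shifts. Take such a shift that is general, and apply Lemmas 1(2) and 10. ∎

The inequality can be strict. The triangular prism, pinned at an edge of a triangle, has $\tau=24$, which equals its known value of $2c_2$. For $K_{3,3}$ we get $\tau=28$, while $2c_2=16$.

## 5. Proper Pebble Games

For the lower bound we cannot shift the equations, so we look for final positions that give regular solutions without a shift.

In a final position, the *red root* of a vertex is the pin reached by following red edges from it. The *blue root* is defined in the same way, and a pin is its own root in both colors. The position is *proper* if the endpoints of every red edge have different blue roots, and the endpoints of every blue edge have different red roots.

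We show that graphs of large girth supply enough proper positions to match Corollary 7.

**Theorem 11 (Growth Rate in the Plane).** $\displaystyle\lim_{n\to\infty}M_2(n)^{1/n}=3$.

Given a pinned graph $H$, let $H^+$ be the ordinary graph obtained by adding two adjacent vertices $a,b$ and joining both to every pin. If $H^+$ has $n$ vertices, it has $2n-3$ edges. The next lemma uses degenerate placements built from trees, in the spirit of Tay's proof of Laman's theorem [23].

**Lemma 12 (Proper positions give realizations).** *If $H$ has $\pi\ge1$ proper final positions, then $H^+$ is a Laman graph and $2c_2(H^+)\ge\pi$.*

**Proof.** Place the $j$-th pin at $(z,w)=(j,-j)$, for $j=1,2,\dots$. For a proper position, give every free vertex the $z$-coordinate of its red root and the $w$-coordinate of its blue root.

A red edge then has $A_e=0$ and $B_e\ne0$, and a blue edge has $B_e=0$ and $A_e\neq0$. So the point is a zero of $F_H$, and it determines the position. As in Lemma 8, the rows of the Jacobian are nonzero multiples of $dA_e$ on one spanning tree and of $dB_e$ on the other. Hence the zero is regular.

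Now consider $(H^+)_{ab}$, in which the former pins are free. Our $\pi$ placements lie in one fiber of its length map. The two edges joining a former pin at $(z,w)$ to $a$ and $b$ have squared lengths $zw$ and $(z-1)(w-1)$. The Jacobian determinant of this pair is $z-w\ne0$.

The full Jacobian is block triangular, with these $2\times2$ blocks and the Jacobian of $F_H$ on its diagonal. All $\pi$ points are therefore regular, and Lemmas 1(2) and 3 apply. ∎

An orientation is *Eulerian* if every vertex has equal in-degree and out-degree. The following estimate is known; see Schrijver [19]. We include its short proof.

**Lemma 13 (Eulerian orientations).** *A $4$-regular graph on $N$ vertices has at least $(3/2)^N$ Eulerian orientations. A $6$-regular graph has at least $(5/2)^N$.*

**Proof.** Let the degree be $2k$. The edges at a vertex can be paired in $(2k-1)!!$ ways. A pairing at every vertex links the edges into closed trails. Directing these trails gives an Eulerian orientation in which every pair has one entering and one leaving edge.

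A given Eulerian orientation has this property for exactly $(k!)^N$ choices of the pairings. So there are at least $((2k-1)!!/k!)^N$ orientations. ∎

**Lemma 14 (Cutting the colored paths).** *Let $L\ge2$ be an integer, and let $K$ be a $4$-regular graph on $N$ vertices with girth at least $2L$. There is a pinned graph with $N$ free vertices, at most $4N/L$ pins, and at least $3^N(eL)^{-4N/L}$ proper final positions.*

**Proof.** Take an Eulerian orientation of $K$. At each vertex, color one outgoing edge red and the other blue. By Lemma 13, there are at least $3^N$ such *colored orientations*. We turn each into a proper position and then group the results.

*Marking.* The directed red cycles are vertex-disjoint and have length at least $2L$. Choose one vertex on each. The *height* of a vertex is the number of red steps from it to the first chosen vertex. Some residue class modulo $L$ contains the heights of at most $N/L$ vertices. Mark those vertices and the chosen ones.

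At most $2N/L$ vertices are marked, and every vertex reaches a marked one in at most $L-1$ red steps. Put the outgoing red edges of the marked vertices into a set $Z$. Repeat the construction for blue. This gives a nonempty set $Z$ of at most $4N/L$ directed edges.

*Cutting.* Replace each directed edge $u\to v$ of $Z$ by an edge from $u$ to a new pin of its own. The resulting pinned graph $H_Z$ depends only on $K$ and $Z$. Keep all the colors and directions. Every path of one color now ends at a pin, so we have a final position of $H_Z$.

*The position is proper.* By symmetry, it suffices to consider a blue edge. If it ends at a pin, then that pin has no other edge, and is the red root of no other vertex.

Otherwise it is an edge $uv$ of $K$. Suppose that $u$ and $v$ have the same red root. Both reach the unique neighbor of that pin in at most $L-1$ red steps. So $K$ contains a red path from $u$ to $v$ of length at most $2L-2$. Together with $uv$, it forms a cycle shorter than the girth, a contradiction.

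*Grouping.* There are $4N$ possible directed edges, so the number of possible sets $Z$ is at most
$$\sum_{j\le 4N/L}\binom{4N}{j}\le(eL)^{4N/L}.$$
Some $Z$ therefore occurs for at least $3^N(eL)^{-4N/L}$ colored orientations. Given $Z$, each of them can be recovered from its position on $H_Z$, so these positions are distinct. ∎

**Proof of Theorem 11.** Corollary 7 gives $\limsup M_2(n)^{1/n}\le3$.

For the other direction, fix $L\ge2$. There is a $4$-regular graph of girth at least $2L$, by Erdős and Sachs [8]. For large $n$, let $K$ consist of as many disjoint copies of it as possible, subject to $N(1+4/L)+2\le n$, where $N$ is the number of vertices of $K$. Then $N/n\to1/(1+4/L)$ as $n\to\infty$.

Take the pinned graph $H$ given by Lemma 14, and add isolated pins until $H^+$ has exactly $n$ vertices. This does not affect the proper positions. Lemma 12 yields
$$\liminf_{n\to\infty}M_2(n)^{1/n}\ \ge\ \Big(3\,(eL)^{-4/L}\Big)^{1/(1+4/L)} .$$
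The right side tends to $3$ as $L\to\infty$. ∎

## 6. Applications

**Triangulated spheres.** The same principle, that realizations are counted by final positions, holds exactly for polyhedra.

Let $G$ be a simple plane triangulation on $n\ge4$ vertices, with outer face $abc$. It is minimally rigid in three dimensions [13]. Place three uncolored pebbles on each inner vertex, and none on $a,b,c$. A final position now covers the $3(n-3)$ inner edges with these pebbles, with no rule about cycles. In other words, it directs the inner edges so that every inner vertex has out-degree $3$.

Let $\sigma(G)$ be the number of final positions. They are in bijection with the Schnyder woods of $G$ [10].

**Theorem 15 (Realizations of Triangulated Spheres).** $c_3(G)=2^{n-4}\sigma(G)$.

The inequality $c_3(G)\le 2^{n-4}\sigma(G)$ is the bound of [2]. For equality, we must show that no solutions are lost at infinity.

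Fix generic lengths on the outer triangle, pin $a,b,c$ accordingly, and choose generic lengths on the inner edges. Write $x\cdot x'=\sum_ix_ix_i'$. We compactify $\mathbb C^3$ by the smooth quadric
$$Q=\{[x:s:t]\in\mathbb P^4:\ x\cdot x=st\},$$
sending $p$ to $[p:p\cdot p:1]$. The points with $t\ne0$ are called *finite*, and the others *infinite*. Assign to each vertex $v$ a point $X_v=[x_v:s_v:t_v]$ of $Q$. The equation of an edge $uv$ becomes
$$s_ut_v+s_vt_u-2\,x_u\cdot x_v=\lambda_{uv}\,t_ut_v. \tag{$*$}$$

The following argument adapts the one used by Gallet, Grasegger, Legerský and Schicho [12] to find zero-sum cycles in flexible polyhedra.

**Lemma 16 (No solutions at infinity).** *In every solution of $(*)$, all the vertices are finite.*

**Proof.** Suppose not. In the subgraph induced by the finite vertices, let $U$ be the vertex set of the component containing $a,b,c$. Let $C$ be a component of $G-U$. Every neighbor of $C$ outside $C$ lies in $U$, and every vertex of $C$ adjacent to $U$ is infinite.

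Consider an infinite vertex $u$ with a finite neighbor $v$ at the point $p_v$. Then $x_u\cdot x_u=0$, and $(*)$ gives
$$s_u=2\,x_u\cdot p_v .$$
In particular $x_u\ne0$, since otherwise all the coordinates of $X_u$ would vanish.

Next, let $u,u'$ be adjacent infinite vertices with a common finite neighbor. Equation $(*)$ gives $x_u\cdot x_{u'}=0$. Two orthogonal isotropic vectors in $\mathbb C^3$ are proportional. The displayed equation then shows that $X_u=X_{u'}$.

Both $C$ and its complement are connected, so the edges between them form a cycle in the dual graph. List them in that cyclic order as $u_iv_i$, with $u_i\in C$ and $v_i\in U$. Consecutive edges lie on a common triangular face. Hence either $u_i=u_{i+1}$, or these two vertices are adjacent and have a common finite neighbor. It follows that all the $X_{u_i}$ are the same point $[x:s:0]$. All the neighbors of $C$ in $U$ therefore lie on the plane $\Pi=\{p: 2\,x\cdot p=s\}$.

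These neighbors span a cycle of $G$. To see this, take the faces that have a vertex in $C$, and the edges that lie on exactly one of those faces. These edges form a subgraph with even degrees. It is nonempty, because $abc$ is not among the faces taken. Each of its edges has both endpoints outside $C$ and adjacent to $C$. So it contains a cycle whose vertices all lie on $\Pi$.

Since $x$ is isotropic, the quadratic form has rank one on $x^\perp$. Thus there is a linear function $\phi$ such that the squared distance between any $p,p'\in\Pi$ is $(\phi(p)-\phi(p'))^2$. Summing the differences of $\phi$ around the cycle gives $\sum\pm\sqrt{\lambda_e}=0$. This is impossible for generic lengths. ∎

**Proof of Theorem 15.** By Witt's theorem, every realization is congruent to one with $a,b,c$ at their pinned positions. The only congruences fixing the pins are the identity and the reflection in their plane. Placements inside that plane have only $2(n-3)$ parameters, so they do not occur for generic lengths. By Lemmas 1 and 16, the system $(*)$ therefore has exactly $2c_3(G)$ solutions on $Q^{n-3}$, and all of them are simple.

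By Bézout's theorem for a product of projective varieties [11], this number equals the intersection product
$$\prod_{uv\ \text{inner edge}}(h_u+h_v).$$
Here $h_v$ is the hyperplane class of the factor indexed by $v$, and $h_a=h_b=h_c=0$.

To expand the product, we choose an endpoint of each inner edge. A term survives precisely when every inner vertex is chosen three times, that is, when the choices form a final position. Each surviving term equals $2^{n-3}$, because $Q$ has degree two. Hence $2c_3(G)=2^{n-3}\sigma(G)$. ∎

For example, the octahedron has two final positions, and the theorem gives its eight realizations.

**Many realizations in space.** Theorem 15 turns triangulations with many Schnyder woods into graphs with many realizations. Felsner and Zickfeld [9] constructed triangulations with about $2.37^n$ Schnyder woods. We reach the base $5/2$ by closing up a large grid, using a version of the closure procedure of Poulalhon and Schaeffer [18].

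Consider an oriented, simple triangulated disk with all out-degrees at most $3$. We say that a vertex of out-degree $j$ holds $3-j$ pebbles.

**Lemma 17 (Closing a disk).** *Suppose that no interior vertex holds a pebble. Then we can add directed edges and an outer triangle on three new vertices, so as to obtain a simple triangulation in a final position. The additions depend only on the disk and on where the pebbles lie.*

**Proof.** By Euler's formula, a disk with boundary length $\beta$ holds $\beta+3$ pebbles.

Suppose that some boundary vertex holds none. Choose such a vertex $v$ so that one of its two neighbors along the boundary, $u$, holds a pebble. Let $u'$ be its other neighbor along the boundary.

We claim that $u$ and $u'$ are not adjacent. Otherwise the triangle $uvu'$ bounds a subdisk containing all the edges at $v$. If this subdisk has $j$ interior vertices, it has $3j+2$ edges other than $uu'$. But those $j$ vertices and $v$ hold no pebbles, so they have $3j+3$ outgoing edges among these, a contradiction.

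We may therefore add the edge $u\to u'$ outside the disk, enclosing $v$. This shortens the boundary and preserves the hypothesis. Repeat until every boundary vertex holds a pebble.

Now list the $\beta+3$ pebbles in cyclic order along the boundary. Exactly three consecutive pairs in this list lie on a common vertex, and cutting the list at these pairs gives three runs. No run contains two pebbles from one vertex, since that vertex would then hold four.

Add an outer triangle $abc$. Spend the pebbles of the three runs on edges directed to $a$, $b$ and $c$, respectively. All the new faces are triangles, and every inner vertex has out-degree $3$. ∎

**Corollary 18.** *For every $n\ge4$, there is a triangulated sphere $G$ on $n$ vertices with $c_3(G)\ge5^{n-O(\sqrt n)}$.*

**Proof.** We may assume that $n\geq 12$. Let $m=\lfloor\sqrt{n-3}\rfloor$, and take the $6$-regular graph on $\mathbb Z_m^2$ with edge directions $(1,0)$, $(0,1)$ and $(1,1)$. Deleting its $4m-1$ wrap-around edges leaves a triangulated disk.

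By Lemma 13, at least $(5/2)^{m^2}2^{-4m}$ Eulerian orientations agree on the deleted edges. Their restrictions to the disk are distinct. They all leave the pebbles in the same places, with none in the interior. Lemma 17 extends all of them to final positions of one triangulation on $m^2+3$ vertices.

Insert the remaining $O(\sqrt n)$ vertices one at a time into inner faces, each with three outgoing edges. The resulting triangulation has $\sigma(G)\ge(5/2)^{n-O(\sqrt n)}$, and Theorem 15 completes the proof. ∎
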